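\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cr}{\operatorname{Cr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Rigidity of Zakeri polynomials of arbitrary degree and rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

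\begin{document}

\begin{abstract}
We prove that two combinatorially equivalent Zakeri polynomials, of any degree and with any irrational rotation number, are conjugate by a quasiconformal map which is conformal on the Fatou set. Such a polynomial has a Siegel or Cremer fixed point whose Mother Hedgehog carries all of the critical points, and its Julia set need not be locally connected. As a consequence, the conjugacy classes in the Zakeri locus of degree $d$ form a torus of dimension $d-2$ for every irrational rotation number. Granting the absence of invariant line fields, announced by Ye, Chen and Zhao, the conjugacy is affine and the Zakeri locus itself is a torus.
\end{abstract}

\maketitle

\section{Introduction}

A family of holomorphic maps is \emph{rigid} if its members can be told apart by combinatorial data alone. For polynomials that are at most finitely renormalizable, rigidity is well understood as long as there is no irrationally indifferent cycle \cite{Hu,AKLS,KS,GP}.

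Much less is known once such a cycle is present. Yang and R.~Zhang \cite{YZ} proved rigidity for non-renormalizable cubic polynomials with a Siegel disk of bounded type, and Drach and Yang \cite{DY} extended this to all degrees. Both results depend on the bounded type condition, which makes the Siegel disk a quasidisk. For a general rotation number the Siegel disk may be absent, and the Julia set may fail to be locally connected. In this paper we remove the arithmetic condition, in every degree, for the maps in which all critical points interact with the indifferent fixed point.

Fix $d\ge3$. For irrational $\theta\in\T:=\R/\Z$, let $\cP_d(\theta)$ be the family of critically marked polynomials
\begin{equation}\label{eq.family}
f(z)=e^{2\pi i\theta}\int_0^z\prod_{i=1}^{d-1}\Bigl(1-\frac{\zeta}{c_i}\Bigr)\,d\zeta,
\qquad c_1=1,\quad c_2,\dots,c_{d-1}\in\C^*.
\end{equation}
For $d=3$ this is, up to rescaling, the family studied in \cite{Za,YZ}.

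If $\theta$ is of bounded type, then $f$ has a Siegel disk $D(f)$ at $0$, and $f$ is called a \emph{Zakeri polynomial} if all $c_i$ lie on $\partial D(f)$. The linearizing map $L:\overline{D(f)}\to\overline\D$, normalized by $L(c_1)=1$, then defines the \emph{critical angles} $\varphi_i\in\T$ by $L(c_i)=e^{2\pi i\varphi_i}$. We write $\varphi(f)=(\varphi_2,\dots,\varphi_{d-1})\in\T^{d-2}$.

Following Dudko, Luo and R.~Zhang \cite{DLZ}, for an arbitrary irrational $\theta$ we define the \emph{Zakeri locus} $\cZ_d(\theta)$ as the set of maps in $\cP_d(\theta)$ that are limits of bounded type Zakeri polynomials. It is enough to use rotation numbers that are \emph{eventually golden}, that is, whose partial quotients are eventually $1$. In a map $f\in\cZ_d(\theta)$ the closed Siegel disk is replaced by the \emph{Mother Hedgehog} $H(f)$. This is a full continuum which contains $0$ and all of the critical points, and which $f$ maps homeomorphically onto itself. The point $0$ is a Cremer point exactly when $\theta$ is not a Brjuno number \cite{BCR,DLZ}.

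The critical angles survive in the limit. We show in \S\ref{sec.hedgehog} that every point of a critical orbit is the landing point of exactly one geodesic ray of $\hat\C\setminus H(f)$ issuing from $\infty$. The rays landing at the points $f^j(c_1)$, $j\ge0$, are cyclically ordered like the angles $j\theta$. The position among them of the ray landing at $c_i$ defines $\varphi_i(f)$.

\begin{defn}
Two maps $f,\tilde f\in\cZ_d(\theta)$ are \emph{combinatorially equivalent} if $\varphi(f)=\varphi(\tilde f)$.
\end{defn}

By a \emph{conjugacy} we always mean an orientation preserving conjugacy on $\C$ that fixes $0$ and respects the marking of the critical points.

\begin{thm}[Rigidity Theorem]\label{thm.main}
Let $d\ge3$ and let $\theta$ be any irrational number. If $f,\tilde f\in\cZ_d(\theta)$ are combinatorially equivalent, then there is a quasiconformal conjugacy between them which is conformal on the Fatou set. In particular, $f=\tilde f$ unless the Julia set of $f$ carries an invariant line field.
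\end{thm}

This yields a topological model that does not depend on the rotation number.

\begin{thm}\label{thm.model}
For every $d\ge3$ and every irrational $\theta$, the map $\varphi:\cZ_d(\theta)\to\T^{d-2}$ is continuous and onto, and its fibers are exactly the topological conjugacy classes in $\cZ_d(\theta)$. Thus
$$
\cZ_d(\theta)/\text{conjugacy}\ \simeq\ \T^{d-2}.
$$
The fibers over a dense $G_\delta$ subset of $\T^{d-2}$ are single points. If $d=3$, all fibers are single points.
\end{thm}

Ye, Chen and Zhao \cite[Thm.~1.1]{YCZ} have announced a proof of the No Invariant Line Fields Conjecture (see also the discussion in \cite{GP}). We use their statement only in the next corollary, and we keep it there as a hypothesis.

\begin{cor}\label{cor.torus}
Assume that Zakeri polynomials of degree $d$ carry no invariant line fields on their Julia sets. Then for each irrational $\theta$ and each $\varphi\in\T^{d-2}$ there is exactly one Zakeri polynomial with these data, and
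$$
\bigcup_{\theta\notin\Q}\cZ_d(\theta)\ \simeq\ \bigl((\R\setminus\Q)/\Z\bigr)\times\T^{d-2}.
$$
\end{cor}

The central locus of \cite{YZ} consists of the Zakeri curve and of limbs attached to it. Our results concern the Zakeri locus only. We do not treat the limbs for rotation numbers of unbounded type.

\subsection{History and strategy of the proof}
For bounded type $\theta$, the parametrization by critical angles is due to Zakeri \cite{Za} in degree three and to G.~Zhang \cite{Zh2} in general. Fu and Su \cite{FS} showed that the cubic Zakeri curve is then a quasicircle. These works rest on Blaschke product models, whose quasiconformal distortion blows up with the partial quotients of $\theta$.

Bounds that are uniform in $\theta$ were found by Dudko and Lyubich \cite{DL} for quadratic polynomials, and were extended to Zakeri polynomials in \cite{DLZ}. Dudko, Lim and Lyubich \cite{DLL}, relying on bounds for bubbles \cite{DLim}, deduced the rigidity of bi-infinite renormalization towers with one critical point. We are not aware of an earlier rigidity theorem for Cremer points whose hedgehog carries several critical orbits.

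Our proof uses neither puzzles nor renormalization. We work with the circle map induced on the prime ends of the hedgehog, a device introduced by P\'erez-Marco \cite{PM} and used in \cite{AL,DL,DLim}. From \cite{DLZ} we need a single geometric fact: each critical value can be reached from outside along a uniform cone. It implies that the circle map obeys the real bounds of Herman and \'Swi\c{a}tek \cite{He,Sw} and the saddle-node estimate of Yoccoz (see \cite{FM}). As in the work of Estevez and de Faria \cite{EF} on smooth multicritical circle maps, combinatorially equivalent circle maps are then quasisymmetrically conjugate. This gives a quasiconformal map between the exteriors of the two hedgehogs.

The difficulty is to extend this map across the hedgehog, which need not be locally connected and is not known to be removable. The new step is Lemma~\ref{lem.inner}. We thicken an approximating Siegel disk by a collar adapted to a given combinatorial level. On the thickened disk, \emph{every} rotation of the boundary is realized by a uniformly quasiconformal self-map. This determines the conformal geometry of the thickened disk up to quasisymmetry, however wild the Siegel boundary inside it may be. Sullivan's pullback argument finishes the proof.

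\subsection{Outline of the paper}
In \S\ref{sec.zakeri} we state the results that we quote. We study the external map in \S\ref{sec.external} and prove real bounds for it in \S\ref{sec.real}. In \S\ref{sec.hedgehog} we pass to arbitrary rotation numbers and define the critical angles. Theorem~\ref{thm.main} is proved in \S\ref{sec.rigidity}. Theorem~\ref{thm.model} and Corollary~\ref{cor.torus} are proved in \S\ref{sec.parameter}.

\section{The Zakeri Polynomials}\label{sec.zakeri}

The symbols $\lesssim$ and $\asymp$, and the words \emph{bounded}, \emph{definite} and \emph{uniform}, refer to constants that depend only on $d$. The maps \eqref{eq.family} with $\theta\in\T$ and connected Julia set form a compact family. Let $\cZ^0$ be the set of Zakeri polynomials of degree $d$ with eventually golden rotation number.

\begin{thm}[\cite{Za,Zh1,Zh2}]\label{thm.bounded}
If $\theta$ is of bounded type, then $D(f)$ is a quasidisk for every $f\in\cP_d(\theta)$. Every vector in $\T^{d-2}$ is the vector of critical angles of a Zakeri polynomial in $\cP_d(\theta)$.
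\end{thm}

\begin{thm}[{\cite[Thm.~A]{DLZ}}]\label{thm.DLZ}
There is $K=K(d)$ such that the following hold.
\begin{enumerate}
\item[(i)] For $f\in\cZ^0$, the set $\overline{D(f)}$ is contained in a closed $K$-quasidisk $\hat Z$, the pseudo-Siegel disk, on which $f$ is injective. The critical values of $f$ lie on $\partial\hat Z$.
\item[(ii)] If $f_m\in\cZ^0$ converge to a map $f$ with irrational rotation number, then the sets $\overline{D(f_m)}$ converge to the Mother Hedgehog $H(f)$. It is the unique full continuum that contains $0$, has a critical point on its boundary, and is mapped homeomorphically onto itself by $f$.
\end{enumerate}
\end{thm}

\begin{rem}
The assertion on critical values is part of the construction to which \cite[Thm.~A]{DLZ} refers. The disk $\hat Z$ is obtained from $\overline{D(f)}$ by filling in parabolic fjords. A fjord lies in a gap between consecutive critical points on $\partial D(f)$ of a closest return iterate, and it begins many steps of that iterate away from the ends of the gap. (See \cite[\S2.1]{DLim} for a summary in the unicritical case.) A critical value of $f$ is one step away from such an end, so it is never covered.
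\end{rem}

Identify $\theta$ with a number in $(0,1)$ and let $p_n/q_n$ be its convergents. Put $\ell_n=|q_n\theta-p_n|$, so that $q_{-1}=0$, $\ell_{-1}=1$, $q_0=1$ and $\ell_0=\theta$. For $n\ge-1$,
$$
\ell_n\equiv\pm q_n\theta \pmod 1,\qquad \ell_{n+2}\le\frac{\ell_n}2,\qquad \frac1{2q_{n+1}}<\ell_n\le\frac1{q_{n+1}}.
$$
Any $q_{n+1}$ consecutive points of an orbit of the rotation by $\theta$ cut $\T$ into arcs of length between $\ell_n$ and $2\ell_n$.

\section{The External Map}\label{sec.external}

In this section and the next, $f\in\cZ^0$, $D=D(f)$ and $\Omega=\C\setminus\overline D$. Note that $\operatorname{diam}D\asymp1$.

Let $\psi:\HH\to\Omega$ be the universal covering from the upper half-plane, with deck transformation $w\mapsto w+1$. It extends to a homeomorphism $\overline\HH/\Z\to\overline\Omega$, which we normalize by $\psi(0)=c_1$. By the Koebe theorem,
\begin{equation}\label{eq.koebe}
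y\,|\psi'(x+iy)|\asymp\dist(\psi(x+iy),\partial\Omega)\qquad\text{for }0<y\lesssim1.
\end{equation}
The curve $y\mapsto\psi(x+iy)$ is the \emph{ray at $x$}.

The map $\psi|_\R$ runs clockwise. Define increasing homeomorphisms $\chi$ and $G$ of $\R$, commuting with $x\mapsto x+1$, by
$$
\psi(\chi(t))=L^{-1}(e^{-2\pi it}),\qquad\chi(0)=0,\qquad G(\chi(t))=\chi(t-\theta).
$$
Then $\psi\circ G=f\circ\psi$ on $\R$. We call $G$ the \emph{external map}. Its \emph{critical points} are the points of $\chi(-\varphi_i+\Z)$, where $\varphi_1=0$, and its \emph{critical values} are their images. A \emph{regular interval} is a component of the complement in $\R$ of the set of critical values.

Since $\Omega$ contains no critical value of $f$, the set $\Omega'=f^{-1}(\Omega)\subset\Omega$ is a punctured disk around $\infty$ which covers $\Omega$ with degree $d$. Hence there is a univalent map $F:\HH\to\HH$ with
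$$
f\circ\psi\circ F=\psi,\qquad F(w+d)=F(w)+1.
$$
The maps $w\mapsto F(w+k)$, $k\in\Z$, are called \emph{branches}.

\begin{lem}\label{lem.branches}
For every regular interval $I$ there is a branch $F_I$ with boundary values $G^{-1}$ on $I$. It extends univalently to $\C\setminus(\R\setminus I)$. Let $v$ be a critical value of $G$ with adjacent regular intervals $I_-<I_+$, and let $m$ be the local degree of $f$ at the corresponding critical point $c$. Then
$$
F_{I_+}(w)=F_{I_-}(w+m-1),
$$
and the $f$-lifts of the ray at $v$ that land at $c$ are the curves $\psi(F_{I_-}(v+k+iy))$ with $0\le k<m$.
\end{lem}

\begin{proof}
Near a non-critical point of $\partial D$, the map $f$ is a homeomorphism which preserves both sides of $\partial D$. This gives $F_I$, and Schwarz reflection extends it.

The set $f^{-1}(D)$ consists of $D$ and $d-1$ other Jordan domains, called bubbles. Their closures meet only at critical points, and $m-1$ bubbles are attached to $D$ at $c$. As $\Omega'$ is connected, no bubble is attached twice. The boundary of each bubble is mapped homeomorphically onto $\partial D$. So, as $x$ runs from $v$ to $v+m-1$, the point $\psi(F_{I_-}(x))\in\partial\Omega'$ goes once around each bubble at $c$, and visits $c$ at $x=v,v+1,\dots,v+m-1$. After that it continues along $\partial D$.
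\end{proof}

\subsection{Cones}
A curve $z(y)\in\Omega$, $0<y\le1$, is a \emph{cone curve at} $a\in\partial\Omega$ if $r(y)=|z(y)-a|$ satisfies the following with uniform constants:
\begin{enumerate}
\item[(a)] $\dist(z(y),\partial\Omega)\asymp r(y)$ and $r(1)\asymp1$;
\item[(b)] $(y'/y)^A\lesssim r(y')/r(y)\lesssim(y'/y)^{1/A}$ for $y'\le y$;
\item[(c)] the arcs $z([y/2,y])$ lift to sets of bounded hyperbolic diameter in $\HH$.
\end{enumerate}

\begin{lem}\label{lem.cone}
If there is a cone curve at $a=\psi(x)$, then the ray at $x$ is a cone curve. If two cone curves at $a$ are lifted so as to end at $x$, then points on them with comparable values of $r$ are at bounded hyperbolic distance.
\end{lem}

\begin{proof}
By \eqref{eq.koebe}, the hyperbolic density of $\Omega$ at $z$ is $\gtrsim1/|z-a|$ when $|z-a|\lesssim1$. With (b) and (c), this shows that the lift of a cone curve is a uniform quasigeodesic in the parameter $\log(1/y)$. It starts at height $\asymp1$, has bounded height, and ends at $x$. By the Morse lemma it is at bounded distance from the vertical segment $x+i(0,1]$, and the logarithm of its height depends quasi-isometrically on $\log y$.

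A bounded hyperbolic displacement of a point satisfying (a) changes its distances to $\partial\Omega$ and to $a$ by bounded factors. So the ray satisfies (a) and (b), and (c) is clear for it. Finally, by (b), the value of $r$ determines the height on the ray up to a bounded factor.
\end{proof}

\begin{lem}\label{lem.lifts}
Let $v$, $c$ and $I_\pm$ be as in Lemma~\ref{lem.branches}. The ray at $v$ is a cone curve at $f(c)$. Its lifts landing at $c$, and the ray at $G^{-1}(v)$, are cone curves at $c$. The points $F_{I_-}(v+iy)$ and $F_{I_+}(v+iy)$ are at bounded hyperbolic distance for $0<y\le1$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm.DLZ}(i) there is a uniformly quasisymmetric homeomorphism of $\C$ sending $\overline\D$ to $\hat Z$ and $1$ to $f(c)$. The image of a suitable segment $(1,1+s_0]$ is a cone curve at $f(c)$. By Lemma~\ref{lem.cone}, so is the ray at $v$. Put $r(y)=|\psi(v+iy)-f(c)|$.

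Let $M(R)=\max_{|z-c|=R}|f(z)-f(c)|$. Then
\begin{equation}\label{eq.M}
sM(R)\le M(sR)\le s^dM(R)\qquad\text{for }s\ge1.
\end{equation}
Define $\rho(y)$ by $M(\rho(y))=r(y)$, and let $z(y)$ be a lift landing at $c$. On the continuum $\{c\}\cup z((0,y])$ we have $|f-f(c)|\lesssim r(y)$. If this continuum has diameter $R$, the Bernstein--Walsh inequality gives $M(R)\lesssim r(y)$. Therefore $|z(y)-c|\lesssim\rho(y)$.

By \eqref{eq.M} and Cauchy's estimate, $|f'|\lesssim r(y)/\rho(y)$ on the disk of radius $\rho(y)$ around $z(y)$. Hence a disk of radius $\asymp\rho(y)$ around $z(y)$ is mapped into $\Omega$, and so it lies in $\Omega'\subset\Omega$. We conclude that
$$
\dist(z(y),\partial\Omega)\asymp|z(y)-c|\asymp\rho(y).
$$
Property (b) follows from \eqref{eq.M}, and (c) from the Schwarz lemma. Since $\rho(y)$ is the same for all these lifts, Lemma~\ref{lem.cone} gives the remaining claims.
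\end{proof}

\subsection{Distortion of the external map}

\begin{prop}\label{prop.branch}
Let $0<y\le1$ and $J=[x-y,x+y]$, and let $I$ be a regular interval meeting $J$. Then
$$
\Im F_I(x+iy)\asymp|G^{-1}(J)|\qquad\text{and}\qquad|F_I(x+iy)-G^{-1}(x)|\lesssim|G^{-1}(J)|.
$$
\end{prop}

\begin{proof}
The interval $J$ contains boundedly many critical values. By the Schwarz lemma and Lemma~\ref{lem.lifts}, all points $F_{I'}(x'+iy)$, with $x'\in J$ and $I'$ meeting $J$, are at bounded hyperbolic distance from one another. Let $Y$ be the height of one of them. The middle half of a regular subinterval of $J$ of length $\asymp y$ has a preimage of length $\asymp Y$, by the Koebe theorem. Thus $|G^{-1}(J)|\gtrsim Y$.

It remains to see that $|F_{I'}(x'+iy)-G^{-1}(x')|\lesssim Y$ for $x'\in I'\cap J$. Let $v$ be the end of $I'$ closest to $x'$, and put $e=|x'-v|$. If $e\ge y$, the Koebe theorem gives the claim. If $e<y$, it shows that $G^{-1}(x')$ is within $O(Y')$ of $F_{I'}(v+ie)$, where $Y'=\Im F_{I'}(v+ie)$. By Lemmas~\ref{lem.cone} and \ref{lem.lifts} we have $Y'\lesssim Y$, and both $F_{I'}(v+ie)$ and $F_{I'}(v+iy)$ are within $O(Y)$ of $G^{-1}(v)$.
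\end{proof}

\begin{cor}\label{cor.G}
The external map has the following properties.
\begin{enumerate}
\item[(i)] It is uniformly quasisymmetric.
\item[(ii)] For intervals $J'\subset J$ we have $|G(J')|/|G(J)|\lesssim|J'|/|J|$.
\item[(iii)] There is a definite $\alpha>0$ such that, if $|J|\le1$ and $J'\subset J$ share an endpoint which is critical, then
$$
|G(J')|/|G(J)|\lesssim(|J'|/|J|)^{1+\alpha}.
$$
\item[(iv)] Away from its critical points, $G$ is a real analytic diffeomorphism with non-positive Schwarzian derivative.
\end{enumerate}
\end{cor}

\begin{proof}
Scales larger than $1$ are handled by periodicity. Part (i) follows from Proposition~\ref{prop.branch} and Harnack's inequality for $\Im F_I$.

Since $F_I$ preserves $\HH$, its Nevanlinna representation gives $F_I'(x)\ge\Im F_I(x+iy)/y$ for $x\in I$. By Proposition~\ref{prop.branch}, the derivative of $G^{-1}$ at any regular point of an interval is therefore at least a definite multiple of its average slope on that interval. This proves (ii).

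By the Schwarz lemma for slit planes, $F_I$ does not expand the hyperbolic metric of any subinterval of $I$. This is (iv).

For (iii), let $v$ be a critical value and put $F=F_{I_-}$. By Lemmas~\ref{lem.branches} and \ref{lem.lifts}, the points $F(v+iy)$ and $F(v+m-1+iy)$ are at hyperbolic distance at most some uniform $R$. If the hyperbolic ball of radius $R+1$ around $F(v+iy)$ lies in $F(\HH)$, then $v+iy$ and $v+m-1+iy$ are at bounded distance, so $y\gtrsim1$. Hence for all $y$ below a definite $y_0$ this ball is not contained in $F(\HH)$. The hyperbolic derivative of $F$ at $v+iy$ is then at most $1-\varepsilon$, with $\varepsilon$ definite. Integrating along the vertical line gives
$$
\Im F(v+iy')/\Im F(v+iy)\gtrsim(y'/y)^{1-\varepsilon}\qquad\text{for }y'\le y\le1.
$$
Now (iii) follows from Proposition~\ref{prop.branch} and (i).
\end{proof}

\section{Real Bounds}\label{sec.real}

We now use the coordinate $t$, in which $G$ is the translation by $-\theta$. For an interval $I$ in the $t$-line put $\|I\|=|\chi(I)|$, and let
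$$
s_n(t)=\|[t,t+\ell_n]\|\qquad(n\ge-1).
$$
For consecutive intervals $U,V,W$ put
$$
\Cr(U,V,W)=\frac{\|U\|}{\|U\cup V\|}\cdot\frac{\|W\|}{\|V\cup W\|}.
$$
The arguments in this section are those of \cite{He,Sw,FM}. We include them because $G$ is not smooth at its critical points.

\begin{lem}\label{lem.cr}
If $U\cup V\cup W$ has length at most $A\ell_n$ and $0\le k\le Aq_{n+1}$, then
$$
\Cr(U-k\theta,V-k\theta,W-k\theta)\le C(A,d)\,\Cr(U,V,W).
$$
\end{lem}

\begin{proof}
The number of translates of $U\cup V\cup W$ by $-j\theta$, $0\le j<k$, that contain a critical point is bounded in terms of $A$ and $d$. At each of these steps $\Cr$ grows by a bounded factor, by Corollary~\ref{cor.G}(ii). At all other steps it does not grow, by Corollary~\ref{cor.G}(iv).
\end{proof}

\begin{lem}\label{lem.comparable}
If $|t-t'|\le\ell_n$, then $s_n(t)\asymp s_n(t')$. Moreover, there is a uniform $\lambda<1$ such that $s_{n+k}(t)\lesssim\lambda^ks_n(t)$ for $k\ge0$.
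\end{lem}

\begin{proof}
We have $s_{-1}\equiv1$, so let $n\ge0$ and write $\ell=\ell_n$. Let $C(t)$ be the value of $\Cr$ on the interval $[t,t+\ell]$ and its two neighbors of the same length. At a minimum point $t_0$ of $s_n$ we have $C(t_0)\ge1/4$. By Lemma~\ref{lem.cr}, $C(t_0+j\theta)\gtrsim1$ for $0\le j\le11q_{n+1}$.

The inequality $C(t)\gtrsim1$ gives $s_n(t)\lesssim s_n(t\pm\ell)$. Recall that $\ell\equiv\pm q_n\theta$. So for each of the points $t_1=t_0+(j+5q_n)\theta$, $0\le j<q_{n+1}$, the numbers $s_n(t_1+k\ell)$ with $|k|\le5$ are comparable. Every $t$ is within $\ell$ of such a point $t_1$ modulo $1$. It is thus enough to prove that $s_n(t')\asymp s_n(t_1)$ when $|t'-t_1|\le2\ell$.

The upper bound is clear. For the lower bound, choose $u\in(t_1+\Z\ell)\cap[t',t'+\ell]$. Assume that $\ell\equiv q_n\theta$; the other case is symmetric. If $\|[t',u]\|\ge s_n(u-\ell)/2$, we are done. Otherwise the triple $[u-\ell,t']$, $[t',u]$, $[u,u+\ell]$ has $\Cr\gtrsim1$. By Lemma~\ref{lem.cr}, so does its translate by $\ell$. Hence $\|[u,t'+\ell]\|\gtrsim s_n(u)$.

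The interval $[t,t+\ell_n]$ contains two adjacent intervals of length $\ell_{n+2}$, and they have comparable size. This gives the geometric decay.
\end{proof}

\begin{lem}\label{lem.iterates}
If $I$ has length at most $A\ell_n$ and $0\le j\le q_{n+1}$, then $G^j$ is quasisymmetric on $\chi(I)$, with constants depending only on $A$ and $d$.
\end{lem}

\begin{proof}
Let $T$ be the $\ell_n$-neighborhood of $I$. Only boundedly many of the intervals $T-k\theta$, $0\le k<j$, contain a critical point. At those steps we use Corollary~\ref{cor.G}(i). Between two such steps, the inverse of the corresponding iterate of $G$ is a composition of branches, univalent on the slit plane over the image of $\chi(T)$. The image of $\chi(I)$ is well inside that of $\chi(T)$, by Lemma~\ref{lem.comparable}. So this iterate has bounded distortion on the image of $\chi(I)$, by the Koebe theorem.
\end{proof}

In the coordinate $t$, the critical points of $G^{q_{n+1}}$ form the set
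$$
S_n=\{j\theta-\varphi_i\ :\ 0\le j<q_{n+1},\ 1\le i<d\}+\Z.
$$
Its gaps have length at most $2\ell_n$.

\begin{lem}\label{lem.spots}
If $t\in S_n$, then $s_{n+1}(t)\asymp s_n(t)$.
\end{lem}

\begin{proof}
Write $q=q_{n+1}$ and $\rho_k=s_{n+1}(t-k\theta)/s_n(t-k\theta)\le1$. Apply Lemma~\ref{lem.cr} to the triple with endpoints $t$, $t+\ell_{n+1}$, $t+\ell_n$, $t+2\ell_n$ and to its translates. By Lemma~\ref{lem.comparable}, the translate by $-k\theta$ has $\Cr\asymp\rho_k$. Hence $\rho_{k'}\lesssim\rho_k$ for $0\le k\le k'\le q$.

For some $j<q$ the point $t-j\theta$ is critical, and then $\rho_{j+1}\lesssim\rho_j^{1+\alpha}$ by Corollary~\ref{cor.G}(iii). Also $q\theta\equiv\pm\ell_{n+1}$, so $\rho_q\asymp\rho_0$ by Lemma~\ref{lem.comparable}. Thus $\rho_0\lesssim\rho_0^{1+\alpha}$, that is, $\rho_0\gtrsim1$.
\end{proof}

\begin{prop}\label{prop.formula}
For all $t\in\R$ and $n\ge-1$,
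\begin{equation}\label{eq.formula}
\frac{s_{n+1}(t)}{s_n(t)}\asymp\Bigl(1+\frac{\dist(t,S_n)}{\ell_{n+1}}\Bigr)^{-2}.
\end{equation}
\end{prop}

\begin{proof}
By Lemmas~\ref{lem.comparable} and \ref{lem.spots}, we may assume that $t$ lies in a gap $(t_-,t_+)$ of $S_n$, at distance at least $5\ell_{n+1}$ from its ends. Let $P$ be $G^{q_{n+1}}$ followed by the integer translation that makes it act as $t\mapsto t\pm\ell_{n+1}$. We treat the sign $+$; the other is symmetric.

Rescale the $x$-line so that $s_n(t)=1$, and put $X=\chi([t_-+2\ell_{n+1},\,t_+-2\ell_{n+1}])$. By the two lemmas, the whole gap and its first and last three steps all have size $\asymp1$. So $P^{-1}$ is univalent on a definite neighborhood of $P(X)$. By the Koebe theorem, $P'\asymp1$ and $|P''|\lesssim1$ on $X$.

The displacement $\xi=P-\mathrm{id}$ satisfies $\xi(\chi(t'))=s_{n+1}(t')$, and it is $\asymp1$ at both ends of $X$. Let $\varepsilon=\xi(x_*)$ be its minimum on $X$. If $\varepsilon$ is not small, the gap has boundedly many steps and we are done. Otherwise $x_*$ is at a definite distance from the ends of $X$, and $P'(x_*)=1$. We claim that
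\begin{equation}\label{eq.xi}
\xi(x)\asymp\varepsilon+(x-x_*)^2\qquad\text{on }X.
\end{equation}

The upper bound holds because $P''$ is bounded. For the lower bound, note that $u=(P')^{-1/2}$ is convex by Corollary~\ref{cor.G}(iv). Since $\xi$ grows to size $\asymp1$ on the right of $x_*$, there is $x_+>x_*$ with $1-u(x_+)\gtrsim1$, and then $x_+-x_*\gtrsim1$. By convexity,
$$
1-u(x)\gtrsim x-x_*\quad\text{on }[x_*,x_+],\qquad u(x)-1\gtrsim x_*-x\quad\text{for }x<x_*.
$$
Integrating $\xi'=P'-1$ gives \eqref{eq.xi} to the left of $x_+$. The set $\{P'\ge1\}$ is an interval, so to the right of $x_+$ the function $\xi$ first increases and then possibly decreases. Hence $\xi\gtrsim1$ there, and the claim is proved.

By Lemma~\ref{lem.comparable}, $\xi$ varies by a bounded factor along each step. So the number of steps from $x$ to an end of the gap is comparable to $1+\int dx/\xi$, the integral being taken from $x$ to that end of $X$. By \eqref{eq.xi}, the smaller of these two numbers is $\asymp\xi(x)^{-1/2}$. This is \eqref{eq.formula}.
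\end{proof}

\section{Hedgehogs and Their Critical Angles}\label{sec.hedgehog}

Now let $\theta$ be any irrational number, and let $f\in\cZ_d(\theta)$ be the limit of $f_m\in\cZ^0$. Put $H=H(f)$ and $\Omega=\C\setminus H$. Passing to a subsequence, we may assume the following.
\begin{itemize}
\item The vectors $\varphi(f_m)$ converge to some $\varphi$.
\item The coverings $\psi_m$ converge to a universal covering $\psi:\HH\to\Omega$. This uses Theorem~\ref{thm.DLZ}(ii) and the Carath\'eodory kernel theorem.
\item The maps $\chi_m$ converge uniformly to a map $\chi$. They are equicontinuous by Lemma~\ref{lem.comparable}.
\end{itemize}

For fixed $n$, the numbers $\ell_n$ and the sets $S_n$ of $f_m$ converge to those defined by $(\theta,\varphi)$. So $\chi$ satisfies Lemma~\ref{lem.comparable} and \eqref{eq.formula}. In particular it is a homeomorphism.

Define $G$, its critical points and values, and the rays by the same formulas as before. For each regular interval $I$, the corresponding branches of $f_m$ converge to a branch $F_I$ of $f$ with boundary values $G^{-1}$ on $I$. Proposition~\ref{prop.branch} passes to the limit, and so does \eqref{eq.koebe}. We will often use the following consequence of \eqref{eq.koebe}: if two curves in $\Omega$ stay at bounded hyperbolic distance and one of them lands, then the other lands at the same point.

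\begin{prop}\label{prop.limit}
The following statements hold.
\begin{enumerate}
\item[(i)] The ray at $\chi(-\varphi_i)$ lands at $c_i$. If the ray at $x$ lands at $z$, then the ray at $G(x)$ lands at $f(z)$.
\item[(ii)] The boundary of $H$ is contained in the Julia set.
\item[(iii)] Every point of a critical orbit is the landing point of exactly one ray.
\item[(iv)] Lemma~\ref{lem.branches} holds for $f$, and the local degree of $f$ at $c_i$ is $1+\#\{j:\varphi_j=\varphi_i\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Lemma~\ref{lem.lifts}, the rays at the critical points of $f_m$ approach their landing points at the uniform rate $y^{1/A}$. This proves the first claim. For the second, choose $I$ with $G(x)\in\overline I$. By Proposition~\ref{prop.branch}, the curve $F_I(G(x)+iy)$ stays at bounded distance from the vertical line over $x$ and tends to $x$. So its image under $\psi$ lands at $z$. Now apply $f$.

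(ii) Let $K(f)\supset H$ be the filled Julia set. Let $O$ be the open set of $x\in\R$ such that $\psi$ maps a half-disk around $x$ into $K(f)$. Suppose that a point of $\partial H$ is in the Fatou set. Then a small circle around it contains a crosscut of $\Omega$ lying in $K(f)$. As $K(f)$ is full, it contains the bounded part of $\Omega$ cut off by this crosscut. So $O$ is not empty.

By Proposition~\ref{prop.branch}, each $w\in\HH$ near $G(x)$ is sent near $x$ by a suitable branch. Hence $G(O)\subset O$, and $O=\R$ by minimality. It follows that $H$ lies in the interior of $K(f)$, and so in a single Fatou component. That component contains both an irrationally indifferent fixed point and a critical point, which is impossible.

(iii) Existence follows from (i). Suppose that the rays at $\chi(t)$ and $\chi(t')$ land at $z=f^k(c_i)$, with $t\not\equiv t'$. Choose $j\ge1$ such that the pairs $\{t,t'\}$ and $\{t-j\theta,t'-j\theta\}$ are linked in $\T$. The first pair of rays closes up at $z$ and the second at $f^j(z)$. The two resulting Jordan curves cross at $\infty$, so they meet again. This forces $f^j(z)=z$. Since $f$ is injective on $H$, the point $c_i$ is periodic, which contradicts (ii).

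(iv) Let $v$ be a critical value of $G$, and consider the critical values of the maps $G_m$ that converge to $v$. Along a subsequence, they appear in a fixed order and correspond to critical points of fixed local degrees $m_1,\dots,m_r$. Put $\mu=1+\sum(m_j-1)$.

By Lemma~\ref{lem.branches}, the branches on the two sides of this cluster differ by the shift $\mu-1$. Index the lifts by means of the left branch. The lifts landing at the first critical point have indices $0,\dots,m_1-1$, those landing at the second have indices $m_1-1,\dots,m_1+m_2-2$, and so on. All of them converge uniformly, by Lemma~\ref{lem.lifts}. So in the limit the $\mu$ lifts with indices $0,\dots,\mu-1$ land at one critical point $c$.

By (i) and (iii), we have $f(c_i)=f(c_j)$ only if $\varphi_i=\varphi_j$. Hence $c$ is the only critical point over $f(c)$, its local degree is exactly $\mu$, and no other lift lands at $c$.
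\end{proof}

By (i) and (iii), the unique ray landing at $f^j(c_1)$ is the ray at $\chi(-j\theta)$, and the unique ray landing at $c_i$ is the ray at $\chi(-\varphi_i)$. So $\varphi$ can be read from the cyclic order of these rays, as described in the introduction. Since $H$ depends only on $f$, so does $\varphi$. We have shown:

\begin{cor}\label{cor.angles}
If $f_m\in\cZ^0$ converge to $f\in\cZ_d(\theta)$, then $\varphi(f_m)\to\varphi(f)$.
\end{cor}

\section{Combinatorial Rigidity}\label{sec.rigidity}

Let $f,\tilde f\in\cZ_d(\theta)$ be combinatorially equivalent. Choose sequences $f_m\to f$ and $\tilde f_m\to\tilde f$ as in \S\ref{sec.hedgehog}. A tilde indicates an object that belongs to $\tilde f$ or $\tilde f_m$. The homeomorphism $\eta=\tilde\chi\circ\chi^{-1}$ conjugates $G$ to $\tilde G$ and matches their critical points.

\begin{lem}\label{lem.qs}
The map $\eta$ is uniformly quasisymmetric.
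\end{lem}

\begin{proof}
Put $Q_n(t)=\tilde s_n(t)/s_n(t)$. By Lemma~\ref{lem.comparable}, $Q_n(t)\asymp Q_n(t')$ for $|t-t'|\le\ell_n$. The right-hand side of \eqref{eq.formula} is the same for both maps, so $Q_{n+1}\asymp Q_n$.

Say that an interval $I$ in the $t$-line has level $n$ if $\ell_{n+1}<|I|\le\ell_n$. Adding up the steps of length $\ell_{n+1}$ in $I$, we find that
$$
|\tilde\chi(I)|/|\chi(I)|\asymp Q_n(t)\qquad\text{for }t\in I.
$$

Let $I$ and $I'$ be adjacent at $t$, with $\|I\|=\|I'\|\le1$, and let their levels be $n\le n'$. Then $s_{n+1}(t)\lesssim\|I\|=\|I'\|\lesssim s_{n'}(t)$. By the geometric decay in Lemma~\ref{lem.comparable}, $n'-n$ is bounded. Hence $Q_n(t)\asymp Q_{n'}(t)$ and $|\tilde\chi(I)|\asymp|\tilde\chi(I')|$. Larger scales are handled by periodicity.
\end{proof}

\subsection{Thickened Siegel disks}\label{ss.thick}
In this subsection only, $f$ denotes a map in $\cZ^0$. Fix a level $N$ and put $q=q_{N+1}$. The points $x_k=\chi(k/q)$, $k\in\Z$, cut $\R$ into intervals which we call \emph{atoms}. Since $1/q\asymp\ell_N$, adjacent atoms have comparable lengths by Lemma~\ref{lem.comparable}.

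Let $\Lambda$ and $\sigma$ be the continuous functions that are affine on each atom and satisfy
$$
\Lambda(x_k)=k,\qquad\sigma(x_k)=x_{k+1}-x_k.
$$
Then $\Lambda'\asymp1/\sigma$ and $|\sigma'|\lesssim1$. So the map
$$
\Theta(x+iy)=\Lambda(x)+iy/\sigma(x)
$$
is a uniformly quasiconformal homeomorphism from the collar $B=\{0\le y\le\sigma(x)\}$ onto the strip $\Sigma=\{0\le y\le1\}$. It conjugates translation by $1$ to translation by $q$.

The \emph{thickened Siegel disk} is the closed Jordan domain $\Delta=\overline D\cup\psi(B)$. Its boundary is parametrized by
$$
\Gamma(u)=\psi(\Theta^{-1}(u+i)),\qquad u\in\R/q\Z.
$$
Let $\mathcal R:\Delta\to\overline\D$ be a Riemann map with $\mathcal R(0)=0$. Define a homeomorphism $\kappa$ of $\R$, with $\kappa(u+q)=\kappa(u)+1$, by $\mathcal R(\Gamma(u))=e^{-2\pi i\kappa(u)}$.

\begin{lem}\label{lem.inner}
The map $\kappa$ is quasisymmetric, with a constant that depends only on $d$.
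\end{lem}

\begin{proof}
We first show that for every $\tau\in\R$ there is a uniformly quasiconformal self-map $\Phi_\tau$ of $\Delta$ with
$$
\Phi_\tau(0)=0,\qquad\Phi_\tau(\Gamma(u))=\Gamma(u+\tau).
$$
Choose $0\le j<q$ and $p\in\Z$ with $|q(p-j\theta)-\tau|\le2$, and put
$$
\gamma(u)=\Lambda\bigl(G^j(\Lambda^{-1}(u))+p\bigr)-\tau.
$$
Since $|\Lambda(\chi(t))-qt|\le1$, we have $|\gamma(u)-u|\le4$. By Lemma~\ref{lem.iterates}, $\gamma$ is uniformly quasisymmetric on intervals of bounded length. These two facts show that it is uniformly quasisymmetric on $\R$.

Let $\beta$ be the Beurling--Ahlfors extension of $\gamma$, normalized so that the identity extends to the identity. As $\gamma-\mathrm{id}$ is bounded, $\beta-\mathrm{id}$ is bounded and its derivative at height $y$ is $O(1/y)$. So for a large uniform $Y$ we can interpolate linearly between $\beta$ and the identity on $\{Y\le y\le2Y\}$. Rescale the vertical coordinate and translate by $\tau$. This gives a uniformly quasiconformal self-map of $\Sigma$ that commutes with translation by $q$, equals $\gamma+\tau$ on the bottom, and is the translation by $\tau$ on the top.

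Transported by $\psi\circ\Theta^{-1}$, it becomes a self-map of $\psi(B)$ that agrees with $f^j$ on $\partial D$. Extend it by $f^j$ to $D$, where $f^j$ is conformal. The curve $\partial D$ is a quasicircle by Theorem~\ref{thm.bounded}, so it is removable, whatever its distortion may be. Hence the resulting map $\Phi_\tau$ is uniformly quasiconformal.

The maps $\mathcal R\circ\Phi_\tau\circ\mathcal R^{-1}$ are uniformly quasiconformal self-maps of $\D$ that fix $0$. Consequently the maps
$$
\kappa_\tau:\kappa(u)\mapsto\kappa(u+\tau),\qquad\tau\in\R,
$$
are uniformly quasisymmetric. Given $\delta>0$, choose $u_0$ that minimizes $\kappa(u_0+\delta)-\kappa(u_0)$. The image under $\kappa$ of $[u_0,u_0+\delta]$ is no longer than the images of its two neighbors of length $\delta$. Applying $\kappa_{u-u_0}$, we get
$$
\kappa(u+\delta)-\kappa(u)\lesssim\kappa(u+2\delta)-\kappa(u+\delta),\qquad
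\kappa(u+\delta)-\kappa(u)\lesssim\kappa(u)-\kappa(u-\delta)
$$
for all $u$. So $\kappa$ is uniformly quasisymmetric.
\end{proof}

\subsection{Extension across the hedgehog}
We return to the pair $f,\tilde f$. Let $\cA$ be the set of quasiconformal homeomorphisms $h$ of $\C$ such that $h(0)=0$, $h(\Omega)=\tilde\Omega$, and $h|_\Omega$ has a lift $\hat h:\HH\to\HH$ with boundary values $\eta$.

\begin{prop}\label{prop.extension}
The set $\cA$ contains a map whose dilatation is bounded in terms of $d$.
\end{prop}

\begin{proof}
Fix $N$. For large $m$, the rotation numbers of $f_m$ and $\tilde f_m$ have the same denominator $q=q_{N+1}$. Apply \S\ref{ss.thick} to both maps, and put $\eta_{N,m}=\tilde\Lambda^{-1}\circ\Lambda$.

As $m\to\infty$, this piecewise affine map converges, together with its slopes, to the map $\eta_N$ that interpolates $\eta$ at the points $\chi(k/q)$. Adjacent atoms are comparable on both sides, so Lemma~\ref{lem.qs} shows that $\eta_N$ is uniformly quasisymmetric. The same then holds for $\eta_{N,m}$ when $m$ is large. Let $\beta_{N,m}$ be its Beurling--Ahlfors extension.

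The map $E(w)=\psi_m(w+i\sigma(\Re w))$ is a uniformly quasiconformal homeomorphism from $\HH/\Z$ onto $\C\setminus\Delta$, with boundary values $\Gamma\circ\Lambda$. On $\C\setminus\Delta$ define
$$
h_{N,m}=\tilde E\circ\beta_{N,m}\circ E^{-1}.
$$
Its boundary values are $\Gamma(u)\mapsto\tilde\Gamma(u)$. In the Riemann coordinates of $\Delta$ and $\tilde\Delta$ they are given by $\tilde\kappa\circ\kappa^{-1}$, which is uniformly quasisymmetric by Lemma~\ref{lem.inner}. So they extend to a uniformly quasiconformal map $\Delta\to\tilde\Delta$ fixing $0$. The curve $\Gamma$ is piecewise analytic. Hence $h_{N,m}$ is uniformly quasiconformal on $\C$.

Now let $N\to\infty$, with $m=m(N)$ growing fast enough. Then $\sigma$ and $\tilde\sigma$ tend to $0$ by Lemma~\ref{lem.comparable}, and $\beta_{N,m}$ converges to the Beurling--Ahlfors extension $\beta$ of $\eta$. A subsequence of $h_{N,m}$ converges to a quasiconformal homeomorphism $h$ with $h(0)=0$ and $h\circ\psi=\tilde\psi\circ\beta$. Thus $h\in\cA$.
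\end{proof}

\subsection{The pullback argument}
Let $h\in\cA$. The map $\hat h$ sends the vertical line over $x$ to a curve at bounded distance from the vertical line over $\eta(x)$. So if the ray at $x$ lands at $z$, then the ray of $\tilde f$ at $\eta(x)$ lands at $h(z)$. By Proposition~\ref{prop.limit}(i),
$$
h(c_i)=\tilde c_i,\qquad h(f(c_i))=\tilde f(\tilde c_i).
$$
Fix a regular interval $I$, and put $F=F_I$ and $\tilde F=\tilde F_{\eta(I)}$.

\begin{lem}\label{lem.lift}
For every $h\in\cA$ there is $h'\in\cA$, with the same dilatation, such that
$$
\tilde f\circ h'=h\circ f\qquad\text{and}\qquad\hat h'=\tilde F\circ\hat h\circ F^{-1}\ \text{ on }F(\HH).
$$
\end{lem}

\begin{proof}
The second formula defines a lift $h':f^{-1}(\Omega)\to\tilde f^{-1}(\tilde\Omega)$ of $h$. By Proposition~\ref{prop.limit}(iv), changing $I$ shifts the arguments of $F$ and $\tilde F$ by the same integer. So $h'$ does not depend on $I$.

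Let $V$ be the set of critical values of $f$, and take a base point $\psi(w_0)$ with $\Im w_0$ large. Label its $f$-preimages $\psi(F(w_0+k))$ by $k\in\Z/d\Z$. Label the $\tilde f$-preimages of $h(\psi(w_0))$ in the same way, using $\tilde F$ and $\hat h(w_0)$. The map $h'$ respects the labels.

The rays at the critical values are disjoint and have distinct landing points. So $\pi_1(\C\setminus V)$ is generated by the loops that run to one of these rays, down the ray, around its landing point, and back. The monodromy of such a loop permutes cyclically the lifts that land at the critical point, in their cyclic order at $\infty$, and fixes the other lifts. By Proposition~\ref{prop.limit}(iv), this permutation of the labels is the same for $f$ and $\tilde f$.

The image of a ray under $h$ is at bounded distance from the corresponding ray of $\tilde f$. Hence the two are homotopic in $\tilde\Omega$ through curves with the same landing point, and $h$ sends each generator to the corresponding generator for $\tilde f$. Therefore $h'$ extends to an isomorphism between the coverings of $\C\setminus V$ and of $\C\setminus h(V)$. Filling in the punctures, we obtain a homeomorphism of $\C$ with $\tilde f\circ h'=h\circ f$. It has the same dilatation as $h$.

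Near a non-critical point $x\in\R$, the map $\hat h'$ is defined on a half-disk, and its boundary values are $\tilde G^{-1}\circ\eta\circ G=\eta$. So if the ray at $x$ lands, then $h'$ and $h$ agree at the landing point. Such landing points are dense in $\partial H$, because accessible points are dense and only finitely many rays are excluded. Hence $h'=h$ on $\partial H$, and $h'(\Omega)=\tilde\Omega$. The lift of $h'|_\Omega$ has boundary values $\eta$ off a discrete set, and so everywhere. Finally, $h'(0)$ is a preimage of $0$ in $\tilde H$, so $h'(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Both Julia sets are connected, so there are $d-1$ conformal conjugacies between the basins of infinity. Lift one of them to a map $\hat b$ defined for large $\Im w$. Then $\hat b\circ F^{-1}$ and $\tilde F^{-1}\circ\hat b$ differ by an integer. Translating by a multiple of $1/(d-1)$ in the logarithmic B\"ottcher coordinate, we can make this integer zero. We obtain a conformal conjugacy $b$ between the basins with a lift satisfying $\tilde F\circ\hat b\circ F^{-1}=\hat b$.

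Take the map given by Proposition~\ref{prop.extension} and modify it quasiconformally near $\infty$, so as to get $h_0\in\cA$ with $\hat h_0=\hat b$ for large $\Im w$. Let $h_{n+1}=h_n'$ be the successive lifts given by Lemma~\ref{lem.lift}. They have the same dilatation, they fix $0$, and they send $c_i$ to $\tilde c_i$.

Let $U$ be the exterior of an equipotential, chosen so that $h_0=b$ on $U$. By induction, $h_n=b$ on $f^{-n}(U)$. A subsequence of $h_n$ therefore converges to a quasiconformal map $h_\infty$ that equals $b$ on the whole basin of infinity. By continuity, $h_\infty$ is a conjugacy on the Julia set.

It remains to correct $h_\infty$ on the bounded Fatou components. All critical points of $f$ and $\tilde f$ lie in the Julia sets, by Proposition~\ref{prop.limit}. By Sullivan's theorem, each bounded Fatou component is thus mapped conformally onto a Siegel disk by some iterate.

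Filled Julia sets are full. So two distinct bounded Fatou components share at most one accessible boundary point, and distinct accesses from one component end at distinct points. It follows that $h_\infty$ respects the dynamics on the set of bounded Fatou components and on their circles of prime ends. On the prime ends of a Siegel disk it conjugates two irrational rotations, so it agrees there with a conformal isomorphism. Pulling back, we find such an isomorphism on every bounded component. These isomorphisms commute with the dynamics.

Each of them is at bounded hyperbolic distance from $h_\infty$, and so agrees with $h_\infty$ on the boundary of its component. By Rickman's lemma \cite[Lem.~2]{DH}, replacing $h_\infty$ by them on finitely many components gives a quasiconformal map with no larger dilatation. Letting these components exhaust the interior of $K(f)$, we obtain in the limit a quasiconformal conjugacy $h$ that is conformal on the Fatou set. It fixes $0$ and respects the marking.

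The Beltrami coefficient of $h$ is invariant and is supported on the Julia set. If there is no invariant line field, it vanishes. Then $h$ is affine and fixes $0$ and $1$, so $f=\tilde f$.
\end{proof}

\section{Rigidity in the Parameter Space}\label{sec.parameter}

We first note that the angles depend continuously on the map. Suppose that $f_k\in\cZ_d(\theta_k)$ converge to a map $f$ with irrational rotation number $\theta$. By Corollary~\ref{cor.angles}, each $f_k$ is close to a map in $\cZ^0$ with nearly the same angles. Applying the corollary to these maps, we get
\begin{equation}\label{eq.continuity}
f\in\cZ_d(\theta)\qquad\text{and}\qquad\varphi(f_k)\to\varphi(f).
\end{equation}
In particular, $\cZ_d(\theta)$ is compact.

\begin{proof}[Proof of Theorem~\ref{thm.model}]
The map $\varphi$ is continuous by \eqref{eq.continuity}. To realize a given vector, take eventually golden numbers $\theta_m\to\theta$, realize the vector for each $\theta_m$ by Theorem~\ref{thm.bounded}, and pass to a limit. So $\varphi$ is onto.

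Maps in the same fiber are conjugate by Theorem~\ref{thm.main}. Conversely, a topological conjugacy sends $H(f)$ to $H(\tilde f)$, by the uniqueness in Theorem~\ref{thm.DLZ}(ii). It preserves the cyclic order of the accesses to the points of the critical orbits. By Lindel\"of's theorem and Proposition~\ref{prop.limit}(iii), each such point has exactly one access, namely that of its ray. Hence $\varphi(f)=\varphi(\tilde f)$. By compactness, $\varphi$ induces a homeomorphism from the quotient onto $\T^{d-2}$.

For the last two claims, recall that an invariant line field for $f$ gives a non-constant holomorphic disk in $\cP_d(\theta)$, passing through $f$ and consisting of maps conjugate to $f$ \cite{MS}.

Suppose that $\varphi_i(f)=k_i\theta$ for all $i$, with integers $k_i\ge0$. By Proposition~\ref{prop.limit}(i), the map $f$ lies in the algebraic subset of $\cP_d(\theta)$ defined by the relations $f^{k_i}(c_1)=c_i$. Every map in $\cP_d(\theta)$ has a critical point with bounded orbit. So this algebraic set lies in the compact connectedness locus, and is therefore finite. Thus $f$ has no invariant line field, and its fiber is $\{f\}$.

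Such angle vectors are dense in $\T^{d-2}$, and the diameter of the fiber is upper semicontinuous. So the fibers over a dense $G_\delta$ set are single points.

Finally, let $d=3$ and fix an angle $\varphi_2$. Choose distinct integers $k_n\ge0$ with $k_n\theta\to\varphi_2$, and maps $f_n\in\cZ_3(\theta)$ with angles $k_n\theta$. Along a subsequence, they converge to a map $f$ in the fiber over $\varphi_2$. The family $\cP_3(\theta)$ has dimension one. If $f$ had an invariant line field, then all maps near $f$ would be conjugate to it. This is impossible, since the maps $f_n$ have distinct angles. By Theorem~\ref{thm.main}, the fiber is $\{f\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.torus}]
Under the hypothesis, Theorems~\ref{thm.main} and \ref{thm.model} show that $f\mapsto(\theta,\varphi(f))$ is a bijection. It is continuous by \eqref{eq.continuity}. If $(\theta_k,\varphi_k)\to(\theta,\varphi)$ with $\theta$ irrational, then the corresponding maps stay in a compact family. By \eqref{eq.continuity}, each of their limit points is the unique Zakeri polynomial with data $(\theta,\varphi)$. Hence the inverse is continuous as well.
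\end{proof}

\end{document}
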